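\documentclass[11pt]{amsart}

\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{maintheorem}{Theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\wed}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\newcommand{\LG}{\mathrm{LG}}
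\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}

\numberwithin{equation}{section}

\title[K3 surfaces of genus 22 and the divisor $\cC_{42}$]{A Mukai model for K3 surfaces of genus 22 and the rationality of the Hassett divisor $\cC_{42}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a projective model of the general $K3$ surface of genus $22$. A harmonic cubic in five variables defines a section of a rank $10$ vector bundle on a Fano $12$-fold, and its zero locus is the disjoint union of such a surface and its Fourier--Mukai partner. We deduce that the moduli space of special cubic fourfolds of discriminant $42$ is rational. We also show that the moduli spaces of $K3$ surfaces of genus $22$ with one or two marked points are rational.
\end{abstract}

\maketitle

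\section*{Introduction}

Let $\cF_g$ be the moduli space of primitively polarized complex $K3$ surfaces of genus $g$, and let $\cF_{g,n}$ be the moduli space of such surfaces with $n$ ordered marked points. For large $g$ the space $\cF_g$ is of general type \cite{GHS07}. For small $g$ there are two basic problems: to describe the general surface by equations, and to decide whether the moduli spaces are rational. Mukai realized the general surface of genus $g\in\{6,\dots,10,12,13,16,18,20\}$ as the zero locus of a section of a vector bundle on a Fano variety (see \cite{Muk88,Muk92,Muk06,Muk16}). Projective models in genus $21$ and $15$ were found recently in \cite{Men26} and \cite{Qui26}.

Genus $22$ has so far been approached through cubic fourfolds. By work of Hassett \cite{Has00}, the space $\cF_{22}$ is birationally a double cover of the divisor $\cC_{42}$ of special cubic fourfolds of discriminant $42$. Lai \cite{Lai17} proved that $\cC_{42}$ is uniruled. Farkas and Verra \cite{FV21} then proved that $\cF_{22,1}$, and with it $\cF_{22}$ and $\cC_{42}$, is unirational. The cubic fourfolds parametrized by $\cC_{42}$ are rational \cite{RS23}, but to our knowledge the rationality of the divisor itself has remained open. We settle this question.

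\begin{maintheorem}
The moduli space $\cC_{42}$ of special cubic fourfolds of discriminant $42$ is rational.
\end{maintheorem}

Our second result strengthens the theorem of Farkas and Verra in two directions.

\begin{maintheorem}
The moduli spaces $\cF_{22,1}$ and $\cF_{22,2}$ are rational.
\end{maintheorem}

Both results follow from a Mukai model in genus $22$. Let $W$ be a $5$-dimensional vector space with a nondegenerate quadratic form, and let $V$ be the $30$-dimensional space of harmonic cubics on $W$. The space $W\otimes\CC^2$ is symplectic, and the quotient
$$Y=\LG(5,W\otimes\CC^2)/\!\!/\SL_2$$
of its Lagrangian Grassmannian is a smooth Fano variety of dimension $12$ and index $3$.

\begin{maintheorem}
There is an $\SO(W)$-equivariant quotient bundle $\cN$ of $V\otimes\cO_Y$ of rank $10$ with the following properties. The zero locus of a general $c\in V$ is the disjoint union of two $K3$ surfaces of genus $22$, which are Fourier--Mukai partners. The general $K3$ surface of genus $22$ arises in this way, and it determines $c$ up to scalars and the action of $\SO(W)$.
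\end{maintheorem}

On a dense open subset the model has elementary equations. Regard $c$ as a symmetric trilinear form. The two surfaces then parametrize the orthonormal bases $e_1,\dots,e_5$ of $W$ and the distinct numbers $t_1,\dots,t_5$ such that
\begin{equation}\tag{$*$}\label{eq:star}
c(e_j,e_j,e_j)=0,\qquad \sum_{i\ne j}\frac{c(e_i,e_i,e_j)}{t_i-t_j}=0\qquad (j=1,\dots,5),
\end{equation}
up to relabelling, sign changes of the $e_i$, and M\"obius transformations of the $t_i$.

The embedding of a $K3$ surface in $Y$ is given by the homomorphisms between two rigid bundles of ranks $5$ and $2$. Pairs of bundles are used in a similar way to map $K3$ surfaces to moduli spaces of Kronecker modules in \cite{Muk16,Qui26}.

We construct $Y$ and $\cN$ in Section~\ref{sec:Y} and study the zero loci in Section~\ref{sec:zero}. The main point is that the homomorphisms which are not surjective form a complete intersection of type $(3,4)$ in $\PP^4$, from which both $c$ and the quadratic form can be recovered. In Section~\ref{sec:general} we prove the third and the first theorem, and in Section~\ref{sec:pointed} the second. We do not decide whether $\cF_{22}$ itself is rational.

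\section{Moduli spaces and stable bundles}

We work over $\CC$ unless another field is named. Projective spaces and projective bundles parametrize lines. Quotients written with a single slash are rational quotients, and $\sim$ denotes birational equivalence.

\subsection{Cubic fourfolds of discriminant $42$}

We need only the following description of $\cC_{42}$.

\begin{theorem}[Hassett \cite{Has00}, Brakkee \cite{Bra21}]\label{thm:HB}
There is a dominant rational map $\cF_{22}\dashrightarrow\cC_{42}$ of degree $2$. Its covering involution $\tau$ sends a very general $(S,H)$ to the moduli space of stable sheaves on $S$ with Mukai vector $(3,H,7)$.
\end{theorem}

\subsection{Stable bundles on $K3$ surfaces of degree $42$}\label{ss:stable}

Let $(S,H)$ be a polarized $K3$ surface with $H^2=42$ over a field $k$ of characteristic zero. For a sheaf $G$ of rank $r$ with $c_1(G)=dH$ we write $v(G)=(r,d,s)$, where $s=\chi(G)-r$, and $\mu(G)=d/r$. The Riemann--Roch formula reads
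$$\chi(G,G')=rs'+r's-42dd'.$$
Stability always means slope stability with respect to $H$. We refer to \cite{HL10} for its general properties.

Over an algebraically closed field we use three results of Mukai \cite[\S3]{Muk87}. A stable sheaf satisfies $\chi(G,G)\le2$. A stable bundle with $\chi(G,G)=2$ is determined by its Mukai vector. If $\Pic S=\ZZ H$, then a simple bundle with $\Ext^1(G,G)=0$ is stable. The last statement is \cite[Prop.~3.14]{Muk87}; Gieseker and slope stability agree there because $rs-21d^2=1$.

The next two lemmas are standard. We will apply them over a function field, so we include the proofs. For the second one compare \cite{Yos99}.

\begin{lemma}\label{lem:galois}
Let $G$ be a stable bundle on $S$. Then $G_{\bar k}\cong\bigoplus_{i=1}^aG_i^{\oplus m}$, where the $G_i$ are pairwise non-isomorphic stable bundles whose isomorphism classes form one Galois orbit.
\end{lemma}

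\begin{proof}
The Harder--Narasimhan filtration descends to $k$, so $G_{\bar k}$ is semistable. Choose a stable locally free subsheaf $G_1$ of the same slope. The sum of all subsheaves isomorphic to a conjugate of $G_1$ is a direct sum as in the statement. It descends to $k$, so it has the same rank and degree as $G$. Being locally free, it is equal to $G_{\bar k}$.
\end{proof}

\begin{lemma}\label{lem:extension}
Assume that $\Pic S=\ZZ H$. Let $G_1,G_2$ be stable bundles with $v(G_i)=(r_i,d_i,s_i)$ and $r_1d_2-r_2d_1=1$. Consider an extension
$$0\to G_1\to G\to G_2^{\oplus l}\to0,\qquad l\ge1,$$
such that no nonzero map $G_2\to G_2^{\oplus l}$ lifts to $G$. Then $G$ is stable.
\end{lemma}

\begin{proof}
Otherwise $G$ contains a stable locally free subsheaf $G'$ of smaller rank with $\mu(G')\ge\mu(G)>\mu(G_1)$. It maps nontrivially to $G_2^{\oplus l}$, so $\mu(G')\le\mu(G_2)$. Equality would give $G'\cong G_2$, contrary to the assumption. Hence
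$$\frac1{r_2\rk G'}\le\mu(G_2)-\mu(G')\le\mu(G_2)-\mu(G)=\frac1{r_2\rk G},$$
a contradiction.
\end{proof}

\subsection{Quotients of vector bundles}

We will use the \emph{no-name lemma} (see \cite{BK85}). It states that if a linear algebraic group $\Gamma$ acts generically freely on an irreducible variety $X$, and $\mathcal E$ is a $\Gamma$-linearized bundle of rank $r$ on $X$, then
$$\mathcal E/\Gamma\sim X/\Gamma\times\Aff^r\qquad\text{and}\qquad\PP(\mathcal E)/\Gamma\sim X/\Gamma\times\PP^{r-1}.$$

\section{A Fano $12$-fold and harmonic cubics}\label{sec:Y}

\subsection{The variety $Y$}\label{ss:Y}

Let $q$ be a nondegenerate symmetric bilinear form on $W\cong\CC^5$. We use it to regard $\Sym^iW$ as the space of forms of degree $i$ on $W$. Let $A$ be a plane with a volume form $[\ ,\ ]$ and a basis $a_0,a_1$ such that $[a_0,a_1]=1$. The space $W\otimes A$ has the symplectic form
$$\omega(u\otimes a,u'\otimes a')=q(u,u')[a,a'].$$
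Let $\LG$ be its Lagrangian Grassmannian, of dimension $15$. We denote the tautological subbundle by $\cU$, so that $\cO(1)=\det\cU^\vee$.

By the Hilbert--Mumford criterion, stability and semistability for $\SL(A)$ coincide on $\LG$, and $\Lambda$ is stable if and only if
$$\dim\Lambda\cap(W\otimes\ell)\le2\quad\text{for every line }\ell\subset A.$$
The unstable locus has codimension at least $5$. A subspace fixed by a nontrivial element of finite order of $\PGL(A)$ is the sum of its intersections with two of the spaces $W\otimes\ell$. Hence $\PGL(A)$ acts freely on the stable locus, and $Y=\LG/\!\!/\SL(A)$ is smooth and projective of dimension $12$. The group $\mathrm O(W)=\SO(W)\times\{\pm1\}$ acts on $Y$ through $\SO(W)$.

An $\SL(A)$-linearized bundle descends to $Y$ precisely when $-1$ acts trivially on it. Thus $\Pic Y=\ZZ H$, where $H$ is the ample class induced by $\cO(2)$. We have
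$$T_Y=\Sym^2\cU^\vee/(\mathfrak{sl}(A)\otimes\cO),\qquad -K_Y=3H.$$
The bundles $U=\cU(1)$ and $E=A\otimes\cO(1)$ descend as well. They satisfy $c_1(U)=2H$ and $c_1(E)=H$, and they fit into an exact sequence
\begin{equation}\label{eq:taut}
0\to U\to W\otimes E\to U^\vee(H)\to0.
\end{equation}

For $v\in W$ put $\langle v,u\otimes a\rangle=q(v,u)a$. This contraction defines a homomorphism $\varphi_v\colon U\to E$. At the point $\Lambda$, the image of $\varphi_v$ lies in the line $\ell$ if and only if $v\otimes\ell\subset\Lambda^\perp=\Lambda$. We set
$$\Gamma_\Lambda=\{[v]\in\PP(W)\;:\;v\otimes\ell\subset\Lambda\text{ for some line }\ell\subset A\}.$$

A general Lagrangian is the graph of a self-adjoint operator with distinct eigenvalues. It therefore has a basis
\begin{equation}\label{eq:frame}
\lambda_i=e_i\otimes\ell_i,\qquad\ell_i=a_0+t_ia_1\qquad(i=1,\dots,5),
\end{equation}
with $e_1,\dots,e_5$ orthonormal and $t_1,\dots,t_5$ distinct. Up to scalars, the $\lambda_i$ are its only decomposable vectors. These Lagrangians give a dense open subset $Y^\circ\subset Y$. It parametrizes the data $(e_i,t_i)$ up to relabelling, sign changes and M\"obius transformations.

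\subsection{Fixed points}

Choose a basis $x,y,z,\bar y,\bar x$ of $W$ in which the nonzero products are $q(x,\bar x)=q(y,\bar y)=q(z,z)=1$. Let $T\subset\SO(W)$ be the maximal torus acting on this basis with weights $\varepsilon,\eta,0,-\eta,-\varepsilon$. Its Weyl group, of order $8$, acts by signed permutations of $\varepsilon$ and $\eta$. Put
\begin{gather*}
\Lambda_0=\langle y\otimes a_0,\ z\otimes a_0+y\otimes a_1,\ \bar y\otimes a_0+z\otimes a_1\rangle,\\
\Lambda_1=\Lambda_0\oplus(x\otimes A),\qquad\Lambda_2=\Lambda_0\oplus\langle x\otimes a_1,\ \bar x\otimes a_1\rangle.
\end{gather*}
Both $\Lambda_1$ and $\Lambda_2$ are stable Lagrangians. Let $Y_z\subset Y$ be the closed subset where $[z]\in\Gamma_\Lambda$.

\begin{lemma}\label{lem:fixed}
\begin{enumerate}
\item[(a)] The $T$-fixed points of $Y\setminus Y_z$ are the Weyl translates of $\Lambda_1$ and $\Lambda_2$. The point $\Lambda_1$ has eight translates.
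\item[(b)] Every nonempty closed $\SO(W)$-stable subset of $Y$ contains $\Lambda_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Lambda$ represent a fixed point outside $Y_z$. Since $\PGL(A)$ acts freely, there is a homomorphism $T\to\PGL(A)$ such that $\Lambda$ is preserved by the diagonal action. After passing to a finite cover of $T$, we may assume that $a_0$ and $a_1$ have weights $\nu$ and $-\nu$. The intersections of $\Lambda$ with opposite weight spaces of $W\otimes A$ are annihilators of each other.

If $2\nu$ is not a nonzero weight of $W$, it follows that $\Lambda$ meets $z\otimes A$ nontrivially, which is excluded. Using the Weyl group we may thus assume that $2\nu=\eta$. The weight spaces are then the two planes
$$\langle z\otimes a_0,\ y\otimes a_1\rangle,\qquad\langle\bar y\otimes a_0,\ z\otimes a_1\rangle$$
and six lines. As $\Lambda$ contains neither $z\otimes a_0$ nor $z\otimes a_1$, it meets each plane in a line which is not a coordinate axis. After rescaling $a_0$ and $a_1$, it contains the last two generators of $\Lambda_0$.

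Moreover, $\Lambda$ contains $y\otimes a_0$ or $\bar y\otimes a_1$. These two cases are exchanged by $y\leftrightarrow\bar y$, $a_0\leftrightarrow a_1$, so we may assume that $\Lambda_0\subset\Lambda$. Finally, $\Lambda$ contains one of $x\otimes a_0,\bar x\otimes a_1$ and one of $x\otimes a_1,\bar x\otimes a_0$. The choice $x\otimes a_0,\bar x\otimes a_0$ is unstable. The other choices give $\Lambda_1$, a translate of $\Lambda_1$, and $\Lambda_2$.

The point $\Lambda_1$ determines the flag $\langle x\rangle\subset\langle x,y\rangle$, so its stabilizer in the Weyl group is trivial.

(b) Such a subset contains a point $\Lambda$ fixed by the Borel subgroup which stabilizes this flag. The set $\Gamma_\Lambda$ is then stable under the Borel subgroup. For a translate of $\Lambda_2$ it has a component given by a nondegenerate $2$-dimensional subspace of $W$, which is not stable.

Suppose that $\Lambda\in Y_z$. Then $\Gamma_\Lambda$ contains the plane $\PP\langle x,y,z\rangle$, which is the closure of the orbit of $[z]$. By stability, this forces $\dim\Lambda\cap(W\otimes\ell)=2$ for all $\ell$. These intersections form a bundle $M$ on $\PP(A)$, and $\omega$ gives an exact sequence
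$$0\to M\to\Lambda\otimes\cO\to W\otimes\cO(1)\to M^\vee\to0.$$
Hence $2\deg M=-5$, which is absurd. By (a), the point $\Lambda$ is a translate of $\Lambda_1$.
\end{proof}

\subsection{The vector bundle of rank $10$}

Define $\Delta\colon\Sym^3W\to W$ by
$$\Delta(u_1u_2u_3)=q(u_1,u_2)u_3+q(u_2,u_3)u_1+q(u_3,u_1)u_2.$$
Its kernel $V$ is the space of harmonic cubics. For $\lambda=u\otimes b$ and $\lambda'=u'\otimes b'$ in $W\otimes A$ and for $a\in A$, put
$$\lambda(a)=[b,a]\,u\in W,\qquad\delta(\lambda\wedge\lambda')=[b,b']\,uu'\in\Sym^2W,$$
and extend linearly. The quadrics in $\delta(\wed^2\Lambda)$ are spanned by the $2\times2$ minors of $\varphi_v$ at $\Lambda$, viewed as functions of $v$. Consider the maps
\begin{align*}
\alpha&\colon\wed^3\cU\otimes A\to W\otimes\wed^2\cU,&\lambda_1\wedge\lambda_2\wedge\lambda_3\otimes a&\mapsto\textstyle\sum_{\text{cyclic}}\lambda_1(a)\otimes\lambda_2\wedge\lambda_3,\\
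\beta&\colon W\otimes\wed^2\cU\to\cU\otimes A,&v\otimes\lambda\wedge\lambda'&\mapsto\lambda\otimes\langle v,\lambda'\rangle-\lambda'\otimes\langle v,\lambda\rangle,\\
\gamma&\colon W\otimes\wed^2\cU\to\Sym^3W\otimes\cO,&v\otimes\lambda\wedge\lambda'&\mapsto v\cdot\delta(\lambda\wedge\lambda'),\\
\kappa&\colon\cU\otimes A\to W\otimes\cO,&\lambda\otimes a&\mapsto\lambda(a).
\end{align*}
They all descend to $Y$. We compute on decomposable vectors of $W\otimes A$, using $[a,b]c+[b,c]a+[c,a]b=0$. This gives $\gamma\alpha=0$ and
\begin{align*}
\beta\alpha(\lambda_1\wedge\lambda_2\wedge\lambda_3\otimes a)&=-\textstyle\sum_{\text{cyclic}}\omega(\lambda_1,\lambda_2)\,\lambda_3\otimes a,\\
(\Delta\gamma-\kappa\beta)(v\otimes\lambda\wedge\lambda')&=\omega(\lambda,\lambda')\,v.
\end{align*}
Since $\cU$ is Lagrangian, we get $\beta\alpha=0$ and $\Delta\gamma=\kappa\beta$. We can therefore define
$$\cK=\gamma(\ker\beta)\subset V\otimes\cO_Y,\qquad\cN=(V\otimes\cO_Y)/\cK.$$

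\begin{proposition}\label{prop:bundle}
The sheaf $\cN$ is locally free of rank $10$, and in equivariant $K$-theory
\begin{equation}\label{eq:Kclass}
[\cN]=[V\otimes\cO]+[\cU\otimes A]-[W\otimes\wed^2\cU]+[\wed^3\cU\otimes A].
\end{equation}
In particular $c_1(\cN)=3H$.
\end{proposition}

\begin{proof}
We show that at every point $\alpha$ is injective, $\beta$ is surjective and $(\beta,\gamma)$ has rank at least $30$. Then $\ker\beta/\operatorname{im}\alpha$ is a bundle of rank $20$ which $\gamma$ embeds as a subbundle, and the statement follows. The three conditions are open and $\SO(W)$-invariant. By Lemma~\ref{lem:fixed}(b) it suffices to check them at $\Lambda_1$.

A basis $\lambda_1,\dots,\lambda_5$ of $\Lambda_1$ is given by the columns of
$$\begin{pmatrix}x&0&y&z&\bar y\\0&x&0&y&z\end{pmatrix},$$
whose rows are the coefficients of $a_0$ and $a_1$. The image of $\gamma$ is the cubic part of the ideal of minors
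$$J=(x^2,\ xy,\ xz,\ x\bar y,\ y^2,\ yz,\ z^2-y\bar y).$$
A basis of $\Sym^3W/J_3$ is
\begin{equation}\label{eq:monomials}
\bar x^3,\quad\bar x^2x,\ \bar x^2y,\ \bar x^2z,\ \bar x^2\bar y,\quad\bar xz^2,\ \bar xz\bar y,\ \bar x\bar y^2,\quad z^2\bar y,\ z\bar y^2,\ \bar y^3.
\end{equation}
Thus $\gamma$ has rank $24$. The kernel of $\delta$ contains
$$\lambda_1\wedge\lambda_3,\qquad\lambda_1\wedge\lambda_4+\lambda_2\wedge\lambda_3,\qquad\lambda_1\wedge\lambda_5+\lambda_2\wedge\lambda_4.$$
Tensoring these with $-\bar x$ and with $\bar y$ gives six elements of $\ker\gamma$. Their images under $\beta$ are the independent vectors
\begin{gather*}
\lambda_3\otimes a_0,\qquad\lambda_4\otimes a_0+\lambda_3\otimes a_1,\qquad\lambda_5\otimes a_0+\lambda_4\otimes a_1,\\
\lambda_1\otimes a_0,\qquad\lambda_1\otimes a_1+\lambda_2\otimes a_0,\qquad\lambda_2\otimes a_1.
\end{gather*}
So $(\beta,\gamma)$ has rank at least $30$. These six vectors lie in $\ker\kappa$, while the image of $\kappa\beta$ is $\Delta(J_3)=\langle x,y,z,\bar y\rangle$. Hence $\beta$ has rank $10$.

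Finally, suppose that $\alpha(\psi_0\otimes a_1-\psi_1\otimes a_0)=0$. Write $\iota_i$ for contraction with the $i$-th vector of the dual basis. The coefficients of $x,y,z,\bar y$ give
$$\iota_1\psi_0+\iota_2\psi_1=0,\qquad\iota_3\psi_0+\iota_4\psi_1=0,\qquad\iota_4\psi_0+\iota_5\psi_1=0,\qquad\iota_5\psi_0=0.$$
Expand $\psi_0$ and $\psi_1$ in $1,\lambda_1,\lambda_2,\lambda_1\wedge\lambda_2$, with coefficients in $\wed\langle\lambda_3,\lambda_4,\lambda_5\rangle$. The last three equations hold for each pair of coefficients separately. For coefficients of degree $2$ or $3$, the fourth and second equations force the coefficient of $\psi_0$ to vanish. The second and third then force the same for $\psi_1$. So both $\psi_i$ are multiples of $\lambda_1\wedge\lambda_2$, and the first equation shows that they are zero.
\end{proof}

For $c\in V$ we denote by $Y_c\subset Y$ the zero locus of the induced section of $\cN$. The cubics in $\cK_\Lambda$ lie in the ideal of minors. Hence
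\begin{equation}\label{eq:vanish}
c\text{ vanishes on }\Gamma_\Lambda\text{ for every }\Lambda\in Y_c.
\end{equation}

\begin{lemma}\label{lem:equations}
At the point \eqref{eq:frame} of $Y^\circ$, the fiber of $\cK$ is the direct sum of the ten lines $\CC e_ie_je_k$ with $i<j<k$ and of the five planes
$$\cK_j=\Big\{\sum_{i\ne j}m_ie_i^2e_j\;:\;\sum_{i\ne j}m_i=\sum_{i\ne j}\frac{m_i}{t_i-t_j}=0\Big\}.$$
Consequently $Y_c\cap Y^\circ$ is defined by the equations \eqref{eq:star}.
\end{lemma}

\begin{proof}
We have $\gamma(e_k\otimes\lambda_i\wedge\lambda_j)=(t_j-t_i)e_ie_je_k$. The map $\beta$ kills this basis vector if $k\ne i,j$, and sends it to $-\lambda_j\otimes\ell_i$ if $k=i$. This gives the fiber. For the last statement, note that a harmonic cubic satisfies $\sum_ic(e_i,e_i,e_j)=0$ for all $j$.
\end{proof}

\section{$K3$ surfaces as zero loci}\label{sec:zero}

Consider the incidence variety
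$$I=\PP(\cK)=\{(\Lambda,[c])\;:\;\Lambda\in Y_c\}\subset Y\times\PP(V).$$
It is a $\PP^{19}$-bundle over $Y$, so it is smooth and irreducible of dimension $31$. Let $I\to B\to\PP(V)$ be the Stein factorization of the second projection. We write $S_b\subset Y$ for the fiber over $b\in B$.

\subsection{Chern numbers}

\begin{proposition}\label{prop:chern}
For general $c\in V$, the locus $Y_c$ is the disjoint union of two smooth $K3$ surfaces. On each of them
$$H^2=42,\qquad v(E)=(2,1,11),\qquad v(U)=(5,2,17).$$
In particular $B\to\PP(V)$ is surjective of degree $2$.
\end{proposition}

\begin{proof}
We compute $\int_Yc_{10}(\cN)\cdot\xi$ for three classes $\xi$ of codimension $2$, using the localization formula \cite{AB84} for $T$.

The harmonic cubic $z^3-3x\bar xz$ is $T$-invariant, and by \eqref{eq:vanish} its section of $\cN$ has no zero on $Y_z$. Hence the fixed components contained in $Y_z$ contribute nothing. By Lemma~\ref{lem:fixed}, the other components are the translates of $\Lambda_1$ and $\Lambda_2$. At both points $a_0$ and $a_1$ have weights $\eta/2$ and $-\eta/2$.

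The weights of $\Lambda_2$ are $3\eta/2,\pm\eta/2,\pm\varepsilon-\eta/2$. By \eqref{eq:Kclass}, the weight $0$ occurs in $\cN_{\Lambda_2}$ with multiplicity $2+2-5+2=1$. So the translates of $\Lambda_2$ contribute nothing either.

The weights of $\Lambda_1$ are $3\eta/2,\pm\eta/2,\varepsilon\pm\eta/2$. We have $\cK_{\Lambda_1}=J_3\cap V$, since both spaces have dimension $20$. Thus the weights of $\cN_{\Lambda_1}$ are those of the monomials \eqref{eq:monomials}, with one copy of $-\varepsilon$ removed. The weights of $T_Y$ are those of $\Sym^2\Lambda_1^\vee$, with one copy each of $0,\eta,-\eta$ removed. The result is shown in Table~\ref{tab:weights}.

\begin{table}[h]
\begin{tabular}{|l|l|}
\hline
common to $\cN$ and $T_Y$&$2\varepsilon-\eta,\ 2\varepsilon,\ 2\varepsilon+\eta,\ \varepsilon,\ \varepsilon+\eta,\ \varepsilon+2\eta,\ \eta,\ 2\eta,\ 3\eta$\\\hline
remaining in $\cN$&$3\varepsilon$\\\hline
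remaining in $T_Y$&$\varepsilon-\eta,\ \varepsilon,\ \varepsilon+\eta$\\\hline
$E$&$2\varepsilon+\eta,\ 2\varepsilon+2\eta$\\\hline
\end{tabular}
\caption{\label{tab:weights}The negatives of the weights at $\Lambda_1$}
\end{table}

The quotient of the Euler classes of $\cN$ and $T_Y$ at $\Lambda_1$ is therefore $3/(\varepsilon^2-\eta^2)$. If $\xi$ restricts to $p\varepsilon^2+p'\varepsilon\eta+p''\eta^2$ at $\Lambda_1$, summation over the Weyl group gives
$$\int_Yc_{10}(\cN)\cdot\xi=12(p-p'').$$
The classes $H^2$, $c_2(T_Y-\cN)$ and $c_2(E)$ restrict to
$$(4\varepsilon+3\eta)^2,\qquad3\varepsilon^2-\eta^2,\qquad(2\varepsilon+\eta)(2\varepsilon+2\eta).$$
The corresponding integrals are $84$, $48$ and $24$.

Since $V$ generates $\cN$, the general $Y_c$ is a smooth surface, and it is nonempty by this computation. Its canonical bundle is trivial by adjunction. Its components are general fibers of $I\to B$, and $B$ is irreducible, so they all have the same Chern numbers. Each of them is a $K3$ or an abelian surface, and the total Euler number is $48$. Hence there are two components, both $K3$ surfaces with $H^2=42$ and $c_2(E)=12$.

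This gives $v(E)$. If $v(U)=(5,2,s)$, then $v(U^\vee(H))=(5,3,s+21)$, and \eqref{eq:taut} yields $s=17$.
\end{proof}

It follows that on these surfaces
\begin{equation}\label{eq:chi}
\chi(E,E)=\chi(U,U)=2,\qquad\chi(U,E)=5.
\end{equation}

\subsection{Stability of the tautological bundles}

Let $k=\CC(B)$ and let $S_k$ be the generic fiber of $I\to B$. We do not yet know its geometric Picard number. However, $\Pic I\to\Pic S_k$ is surjective, and $\Pic I$ is generated by $H$ and the hyperplane class of $\PP(V)$. Hence
$$\Pic S_k=\ZZ H.$$
Note also that the generic point of $S_k$ maps to the generic point of $Y$.

\begin{proposition}\label{prop:stable}
The bundles $E$ and $U$ are stable on $S_{\bar k}$.
\end{proposition}

\begin{proof}
Regard $\varphi_v$ as a section of $\cU^\vee\otimes A$ and $\wed^2\varphi_v$ as a section of $\wed^2\cU^\vee$. Then $(\wed^2\varphi_{v_1})\wedge(\wed^2\varphi_{v_2})\wedge\varphi_{v_3}$ is a section of $E$. For $(v_1,v_2,v_3)=(e_1+e_2,e_3+e_4,e_5)$, its value at \eqref{eq:frame} is a nonzero multiple of $\ell_5$. Permuting the indices, we see that $E$ is generically generated by its sections.

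Suppose that $E$ is not stable on $S_k$. Then it has a saturated subsheaf $\cO(dH)$ with $d\ge1$, and the quotient has a nonzero section. This forces $d=1$ and the quotient to be $\cO$, contradicting $c_2(E)=12$. So $E$ is stable on $S_k$. Since $\chi(E)=13$ is odd, Lemma~\ref{lem:galois} shows that it remains stable on $S_{\bar k}$.

Suppose next that $U^\vee(H)$ has a torsion free quotient $Q\ne0$ on $S_k$ with $\rk Q\le4$ and $\mu(Q)\le3/5$. By \eqref{eq:taut} we have $\mu(Q)\ge1/2$, and hence $\mu(Q)=1/2$. The kernel of $W\otimes E\to Q$ is saturated of slope $1/2$, so it equals $W'\otimes E$ for a proper subspace $W'\subset W\otimes k$. This kernel contains $U$, which contradicts \eqref{eq:frame} at the generic point. So $U$ is stable on $S_k$. Its degree $84$ is prime to $5$, and Lemma~\ref{lem:galois} applies again.
\end{proof}

\subsection{A complete intersection in $\PP^4$}

For $S=S_b$ we set
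$$Z=\{([v],s,\ell)\in\PP(W)\times\PP(E|_S)\;:\;\varphi_v(U_s)\subset\ell\}.$$
Let $\pi\colon Z\to S$ be the projection, and let $\Sigma\subset\PP(W)$ be the image of $Z$. Thus $\Sigma$ consists of the points $[v]$ for which $\varphi_v$ is not surjective on $S$.

\begin{proposition}\label{prop:sigma}
Let $b\in B$ be general, with image $[c]\in\PP(V)$.
\begin{enumerate}
\item[(a)] The surface $Z$ is smooth, the map $Z\to\Sigma$ is birational, and $\Sigma$ is the complete intersection of the cubic $\{c=0\}$ and a quartic.
\item[(b)] The surface $\Sigma$ is normal and irreducible. The pull-back of a nonzero holomorphic $2$-form on $S$, viewed as a rational form on $\Sigma$, has as its divisor the section of $\Sigma$ by the quadric $\{q(v,v)=0\}$.
\end{enumerate}
In particular, the rational map $\Sigma\dashrightarrow S$ determines $c$ and $q$ up to scalars.
\end{proposition}

\begin{proof}
(a) We argue over $k$. The variety $\mathcal Z$ of all $([v],\Lambda,\ell)$ with $v\otimes\ell\subset\Lambda$ is an $\LG(4,8)$-bundle over $\PP(W)\times\PP(A)$. So it is smooth and irreducible of dimension $15$, and it has degree $5$ over $\LG$. We obtain $Z_k$ from $\mathcal Z$ by descending to $Y$, pulling back to $I$ and taking the generic fiber over $B$. Hence $Z_k$ is a smooth integral surface over $k$, and $\pi$ is generically finite.

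Let $h$ be the hyperplane class of $\PP(W)$ and let $\zeta=c_1(E/\ell)$ on $\PP(E)$. The surface $Z_k$ is the zero locus of a section of $U^\vee(\zeta+h)$. We have $c_2(U)=72$, $H\zeta^2=42$ and $\zeta^3=30$. Therefore
$$h^2\cdot Z_k=c_3(U^\vee(\zeta))=3c_2(U)\zeta-12H\zeta^2+10\zeta^3=216-504+300=12.$$

By \eqref{eq:vanish}, the integral surface $\Sigma_k$ lies on the cubic threefold $\{c=0\}$. This threefold is smooth, because $V$ has no base points. By the Lefschetz theorem, $\Sigma_k$ is cut out on it by a form of some degree $e$, and $e\cdot\deg(Z_k/\Sigma_k)=4$. It remains to show that $\Sigma_k$ lies on no quadric.

Outside finitely many points of $S_k$ the fibers of $\pi$ are finite. At such a point the $2\times2$ minors define a subscheme of the expected codimension $4$ in $\PP(W)$, so they are linearly independent by the Eagon--Northcott resolution. Thus $\delta$ embeds $\wed^2\cU$ as a subbundle of $\Sym^2W\otimes\cO$ outside a finite set. At the point \eqref{eq:frame}, its image is the space of all quadrics vanishing at $e_1,\dots,e_5$. A quadric containing $\Sigma_k$ would therefore give a nonzero section of $\wed^2\cU=(\wed^2U)(-H)$ on $S_k$. This is impossible, since this bundle is semistable of slope $-1/5$.

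(b) We claim that $\pi$ is ramified at every point with $q(v,v)=0$. If $\Lambda\cap(W\otimes\ell)$ has dimension $2$, the fiber of $\pi$ through the point has positive dimension. Otherwise $\Lambda+W\otimes\ell=(v\otimes\ell)^\perp$, and this space contains $v\otimes A$. Choose a basis $a,a'$ of $A$ with $a\in\ell$. Then $v\otimes a'+v'\otimes a\in\Lambda$ for some $v'\in W$, which gives a nonzero tangent vector to the fiber. This proves the claim.

The divisor $D=\{q(v,v)=0\}$ on $Z$ is reduced, because $\mathcal Z\to\PP(W)$ is smooth. So the divisor $R$ of the pulled-back $2$-form satisfies $R\ge D$. Let $C$ be a general hyperplane section of $\Sigma$. Its preimage $\widetilde C\subset Z$ is its normalization, and adjunction gives
$$-2\chi(\cO_{\widetilde C})=(R+h)\cdot h\ge3h^2=36=-2\chi(\cO_C).$$
On the other hand $\chi(\cO_{\widetilde C})\ge\chi(\cO_C)$, with equality only if $C$ is smooth. So $C$ is smooth and $(R-D)\cdot h=0$. The complete intersection $\Sigma$ is then regular in codimension one, hence normal and irreducible. The divisor $R-D$ is contracted by $Z\to\Sigma$, which proves (b).
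\end{proof}

\section{Construction of general $K3$ surfaces of genus $22$}\label{sec:general}

\subsection{Parameter count}

Let $B^\circ\subset B$ be a dense open $\SO(W)$-stable subset over which the conclusions of Propositions~\ref{prop:chern}, \ref{prop:stable} and~\ref{prop:sigma} hold and $\dim\Hom(U,E)$ is constant. The class $H$ is primitive on $S_b$ because $42$ is squarefree. We obtain a morphism
$$m\colon B^\circ\to\cF_{22},\qquad b\mapsto(S_b,H).$$

\begin{theorem}\label{thm:model}
The morphism $m$ is dominant. For $b\in B^\circ$, the map $v\mapsto\varphi_v$ identifies $W$ with $\Hom(U,E)$ on $S_b$. For $b,b'\in B^\circ$, every isomorphism $(S_b,H)\cong(S_{b'},H)$ is induced by an element of $\SO(W)$ which sends $b$ to $b'$.
\end{theorem}

\begin{proof}
Stability gives $\Ext^2(U,E)=\Hom(E,U)^\vee=0$. By \eqref{eq:chi} we can write $\dim\Hom(U,E)=5+n$, where $n=\dim\Ext^1(E,U)$.

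\emph{Step 1. We have $n\le1$, and if $n=1$ then $S_{\bar k}$ has Picard number at least $7$.}
Let $1\le l\le\min(n,2)$. An $l$-dimensional subspace of $\Ext^1(E,U)$ defines an extension
$$0\to U\to G\to E^{\oplus l}\to0$$
on $S_k$, which is stable by Lemma~\ref{lem:extension}. Decompose $G_{\bar k}$ as in Lemma~\ref{lem:galois}. The multiplicity of the summands divides both $\rk G=5+2l$ and $c_1(G)=(2+l)H$, so it equals $1$. Hence the number of summands is $\dim\Hom(G,G)$, and
$$5+2l\ge\dim\Hom(G,G)\ge\tfrac12\chi(G,G)=1+5l+l^2.$$
This excludes $l=2$. For $l=1$ it shows that $G_{\bar k}$ is a sum of seven distinct line bundles, which the Galois group permutes transitively. Some element then acts on them as a $7$-cycle, so their differences span a lattice of rank $6$. This lattice is orthogonal to $H$, and Step~1 follows.

\emph{Step 2. The fibers of $m$.}
Fix a surface $(S,H)$ in the image of $m$, with its bundles $U$ and $E$. Consider a point $b\in B^\circ$ together with a polarized isomorphism $S\cong S_b$. By Mukai's uniqueness theorem, the bundles $U$ and $E$ on $S_b$ pull back to the given ones. We get a linear map $j_b\colon W\to\Hom_S(U,E)$, well defined up to a scalar. It is injective by \eqref{eq:frame}. Its image is a point of the Grassmannian $\mathrm{Gr}(5,5+n)$, which depends algebraically on $b$ and on the isomorphism.

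Suppose that two such pairs give the same image, so that $j_b=j_{b'}\circ g$ with $g\in\GL(W)$. Then $g$ carries $Z_b$ to $Z_{b'}$ inside $\PP(W)\times\PP(E)$. By Proposition~\ref{prop:sigma}, it preserves the quadric and carries the cubic of $b$ to the cubic of $b'$. After rescaling we have $g\in\SO(W)$. A point of $Y^\circ$ is determined by its five pairs $([e_i],[\ell_i])$, which form the corresponding fiber of $\pi$. Hence $g$ induces the composite isomorphism $S_b\cong S\cong S_{b'}$, and $gb=b'$.

\emph{Step 3. Conclusion.}
By Step~2, the fibers of $m$ have dimension at most $10+5n$. If $n=1$, then the image of $m$ has dimension at most $13$ by Step~1. This gives $29=\dim B\le13+15$, which is false. So $n=0$, and the image of $m$ has dimension at least $19$. The Grassmannian is now a point, and the last assertion follows from Step~2.
\end{proof}

\begin{corollary}\label{cor:quotients}
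Let $I^\circ$ be the preimage of $B^\circ$ in $I$. Then
$$\cF_{22}\sim B/\SO(W),\qquad\cF_{22,1}\sim I/\SO(W),\qquad\cF_{22,2}\sim(I^\circ\times_{B^\circ}I^\circ)/\SO(W).$$
\end{corollary}

\subsection{The second component}

By Corollary~\ref{cor:quotients} there is a dominant rational map
$$\Psi\colon\cF_{22}\dashrightarrow\PP(V)/\SO(W)$$
of degree at most $2$. Theorem~\ref{thm:model} and Proposition~\ref{prop:sigma} describe it intrinsically. Given $S$, let $U$ and $E$ be its stable bundles with Mukai vectors $(5,2,17)$ and $(2,1,11)$. Let $\Sigma\subset\PP\Hom(U,E)$ be the locus of maps which are not surjective. Then $\Psi(S)$ is given by the cubic containing $\Sigma$ and by the quadric which cuts out the divisor of the $2$-form coming from $S$.

\begin{proposition}\label{prop:partner}
We have $\Psi\circ\tau=\Psi$.
\end{proposition}

\begin{proof}
Let $S$ be very general and let $\hat S=\tau(S)$. Both surfaces have Picard number $1$ and lie in the image of $m$. We mark the objects attached to $\hat S$ with a hat. The points of $\hat S$ are the stable sheaves $G$ on $S$ with $v(G)=(3,1,7)$. They are locally free, since otherwise their double duals would violate the bound $\chi\le2$ of Subsection~\ref{ss:stable}. As $\gcd(3,7)=1$, there is a universal bundle $\cG$ on $S\times\hat S$. Its dual is the kernel of a derived equivalence $\Phi$ from $S$ to $\hat S$ (see \cite[Ch.~10]{Huy06}).

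We have $\chi(G,U)=2$ and $\chi(G,E)=5$, and the groups $\Ext^2$ vanish by stability. The groups $\Ext^1$ vanish as well. Indeed, a nonsplit extension $G'$ of $U$ or of $E$ by $G$ would be stable by Lemma~\ref{lem:extension}, and it would have $\chi(G',G')=6$ or $12$. Hence $\Phi(U)$ and $\Phi(E)$ are bundles of ranks $2$ and $5$, with fibers $\Hom(G,U)$ and $\Hom(G,E)$. They are simple and rigid, and therefore stable.

The degree of $\Phi(U)$ is an odd multiple of $\hat H^2$. After twisting $\cG$ we may thus assume that $\Phi(U)\cong\hat E\cong\hat E^\vee(\hat H)$. Write $v(\Phi(E))=(5,d,s)$. Then \eqref{eq:chi} gives
$$5s=21d^2+1,\qquad2s+55-42d=5,$$
so $d\in\{2,3\}$. Since $\Hom(\Phi(U),\Phi(E))\ne0$, we must have $d=3$, that is, $\Phi(E)\cong\hat U^\vee(\hat H)$. Applying $\Phi$ and transposing, we obtain an isomorphism
$$\Hom(U,E)\cong\Hom(\hat U,\hat E),\qquad\varphi\mapsto\hat\varphi.$$
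The map $\hat\varphi$ fails to be surjective at $[G]$ exactly when $\varphi$ kills a nonzero map $G\to U$.

Let $[\varphi]\in\Sigma$. By stability, the image of $\varphi$ has rank $2$ and first Chern class $H$. So its cokernel has finite length $l\ge1$. Its kernel has Mukai vector $(3,1,6+l)$. It is stable, because subsheaves of $U$ of rank at most $2$ have slope at most $0$. The bound $\chi\le2$ now gives $l=1$. We thus have an exact sequence
\begin{equation}\label{eq:fourterm}
0\to G\to U\xrightarrow{\ \varphi\ }E\to\cO_s\to0
\end{equation}
with $s\in S$ and $[G]\in\hat S$. Therefore $\Sigma\subset\hat\Sigma$, and these irreducible surfaces are equal. The two rational maps from $\Sigma$ to $S$ and $\hat S$ send $[\varphi]$ to $s$ and to $[G]$.

It remains to compare the $2$-forms. By \eqref{eq:fourterm}, the class $c_2(G)+[s]\in\mathrm{CH}_0(S)$ does not depend on $\varphi$. By Mumford's theorem (\cite{Mum68}, see \cite[\S10.2]{Voi03}), a family of rationally equivalent zero-cycles induces the zero map on holomorphic $2$-forms. Let $\omega_S$ be a nonzero $2$-form on $S$. It follows that $\omega_S$ and the form $-c_2(\cG)^*\omega_S$ on $\hat S$ have the same pull-back to $\Sigma$. So $S$ and $\hat S$ determine the same cubic and the same quadric.
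\end{proof}

Since $\tau$ is not the identity, $\Psi$ has degree $2$ and $\tau$ is its covering involution. Together with Theorem~\ref{thm:HB}, this gives the following statement and completes the proof of the third theorem of the introduction.

\begin{corollary}\label{cor:C42}
For general $c$, the two components of $Y_c$ are exchanged by $\tau$, and
$$\cC_{42}\sim\PP(V)/\SO(W).$$
\end{corollary}

\subsection{Application: cubic fourfolds of discriminant $42$}

We now forget the quadric and fiber over the moduli space of cubic threefolds. The latter becomes rational after multiplication by a small projective space. General bounds of this kind are given in \cite{BBB12}; the case we need has a short proof.

\begin{theorem}\label{thm:C42}
The divisor $\cC_{42}$ is rational.
\end{theorem}

\begin{proof}
For $n=4,5$ the group $\PGL_n$ acts generically freely on $\PP(\Sym^3\CC^n)$. Let $M_n$ be the quotient. The moduli space $M_4$ of cubic surfaces is rational (see \cite[\S9.4]{Dol12}). Since $n$ is prime to $3$, any $\SL_n$-linearized bundle on $\PP(\Sym^3\CC^n)$ with a central character becomes $\PGL_n$-linearized after a twist. So the no-name lemma applies to its projectivization.

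The quotient $\PP(V)/\SO(W)$ parametrizes, up to $\PGL(W)$, the pairs
$$([c],[q])\in\PP(\Sym^3W)\times\PP(\Sym^2W^\vee)$$
such that $q$ is nondegenerate and the contraction of $c$ with $q$ is zero. For a smooth cubic $c$, the last condition amounts to five independent linear equations on $q$. The general harmonic cubic is smooth. Hence these pairs form birationally a $\PP^9$-bundle over $\PP(\Sym^3W)$, and Corollary~\ref{cor:C42} gives
$$\cC_{42}\sim M_5\times\PP^9.$$

It suffices to show that $M_5\times\PP^4$ is rational. By the no-name lemma, it is birational to the moduli space of pairs consisting of a cubic threefold and a point of the ambient $\PP^4$. Move the point to $(1:0:0:0:0)$ and complete the cube. The equation becomes $x_0^3+x_0f_2+f_3$, with $f_i$ a form of degree $i$ in the other four variables. Thus
$$M_5\times\PP^4\sim(\Sym^2\CC^4\oplus\Sym^3\CC^4)/\GL_4.$$
The quotient of this representation by the center of $\GL_4$ is birational to the line bundle $\cO(-3,2)$ on $\PP(\Sym^2\CC^4)\times\PP(\Sym^3\CC^4)$. Applying the no-name lemma twice, we find $M_5\times\PP^4\sim M_4\times\PP^9\times\Aff^1$, which is rational.
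\end{proof}

\section{Pointed $K3$ surfaces of genus $22$}\label{sec:pointed}

\subsection{Application: the universal $K3$ surface}

\begin{theorem}\label{thm:one}
The moduli space $\cF_{22,1}$ is rational.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:quotients} we have $\cF_{22,1}\sim\PP(\cK)/\mathrm O(W)$. The group $\mathrm O(W)$ acts simply transitively on orthonormal bases, so we may fix the basis $e_1,\dots,e_5$. The spaces of Lemma~\ref{lem:equations} then form a vector bundle on the moduli space $M_{0,5}$ of the points $t_i$. Our variety is birational to the quotient of this bundle by $\CC^*\times(\{\pm1\}^5\rtimes\mathfrak S_5)$.

The group $\mathfrak S_5$ acts faithfully on $M_{0,5}$. Hence $\cK_5$ has a rational frame invariant under $\mathfrak S_4$, and we transport it to the other $\cK_j$. This gives coordinates $u_j,u'_j$ on $\cK_j$. Let $c_{ijk}$ be the coefficient of $e_ie_je_k$. The group $\mathfrak S_5$ permutes the indices, and the $j$-th sign change acts by $-1$ on the coordinates carrying the index $j$. The quotient by $\CC^*\times\{\pm1\}^5$ is therefore birational to $M_{0,5}\times\PP^4\times\Aff^{15}$, with coordinates
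$$(u_1^2:\dots:u_5^2),\qquad\frac{u'_j}{u_j},\qquad\frac{c_{ijk}\,(u_1^2+\dots+u_5^2)}{u_iu_ju_k}.$$
These are permuted by $\mathfrak S_5$. By the no-name lemma, $\cF_{22,1}\sim M_{0,5}/\mathfrak S_5\times\Aff^{19}$. The first factor is a unirational surface, hence rational.
\end{proof}

\subsection{Application: two marked points}

Two general points of $Y$ lie on some $Y_c$. We have to show that they can be placed on the same component.

\begin{lemma}\label{lem:two}
For general $b\in B$ and general $\Lambda,\Lambda'\in S_b$, the map $V\to\cN_\Lambda\oplus\cN_{\Lambda'}$ is surjective.
\end{lemma}

\begin{proof}
It suffices to find a point $(\Lambda,[c])\in I$ and a vector $\xi\in T_\Lambda Y$ with the following properties.
\begin{enumerate}
\item[(i)] The map $\cK_\Lambda\to\cN_\Lambda$ which sends a section to its derivative along $\xi$ is surjective.
\item[(ii)] The derivative of the section $c$ along $\xi$ vanishes.
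\item[(iii)] The derivative of the section $c$ at $\Lambda$ has rank $10$.
\end{enumerate}
Indeed, the triples satisfying (ii) and (iii) form the relative tangent bundle over the smooth locus of $I\to\PP(V)$, which is irreducible. So (i) then holds for a general tangent vector of a general $S_b$. The corresponding subscheme of length $2$ imposes $20$ conditions on $V$. By semicontinuity, so do two general points of $S_b$.

We work at a point \eqref{eq:frame} and write $c_{ijk}=c(e_i,e_j,e_k)$. Let $f_j$ and $f'_j$ be the two left-hand sides in \eqref{eq:star}. Let $M=(\partial f'_j/\partial t_k)$, so that $M_{jk}=-c_{kkj}/(t_k-t_j)^2$ for $j\ne k$. By Lemma~\ref{lem:equations}, as $c$ runs through $\bigoplus_j\cK_j$, the matrix $M$ runs through all matrices whose rows annihilate the vectors $(1)_k$, $(t_k)_k$ and $(t_k^2)_k$. Setting $\Pi_k=\prod_{i\ne k}(t_k-t_i)$, we can write
$$M_{jk}=\frac{p_j+t_kr_j}{\Pi_k},\qquad\theta_{ikj}=\frac{2c_{ijk}}{(t_k-t_i)(t_i-t_j)(t_k-t_j)}.$$
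The vectors $p,r\in\CC^5$ and the alternating $3$-form $\theta$ are linear coordinates on $\cK_\Lambda$.

Represent a tangent vector by a pair $(\sigma,\dot t)$, where $\sigma\in\wed^2\CC^5$ is a skew matrix and $\dot e_i=\sum_{k\ne i}\sigma_{ik}(t_i-t_k)^{-2}e_k$. Put $D=\operatorname{diag}(t_j)$. Differentiating \eqref{eq:star} gives
\begin{equation}\label{eq:derivative}
\dot f_j=-\frac3{\Pi_j}(\sigma p+D\sigma r)_j,\qquad\dot f'=M\dot t+\theta(\sigma\wedge\,\cdot\,)+L(\sigma).
\end{equation}
Here $L$ is linear in $\sigma$ and does not depend on $\theta$; it collects the terms in which $c$ has a repeated index.

Take $t_j=\exp(2\pi\sqrt{-1}\,j/5)$, and let $w_l=(t_j^l)_j$ for $l\in\ZZ/5$. Then $Dw_l=w_{l+1}$, and the scalar product $w_l\cdot w_{l'}$ is $5$ if $l+l'=0$ and $0$ otherwise. We choose
$$p=w_1,\qquad r=w_{-1},\qquad\xi=(\sigma_0,0),\qquad\sigma_0=w_2\wedge w_1-w_{-2}\wedge w_{-1}.$$
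The images of $\sigma_0$ and $D\sigma_0$ span $\CC^5$. Since $\sigma_0$ has rank $4$, the map $\theta\mapsto\theta(\sigma_0\wedge\,\cdot\,)$ is surjective. By \eqref{eq:derivative}, this proves (i).

We have $\sigma_0p+D\sigma_0r=0$. Choose $\theta_0$ with $\theta_0(\sigma_0\wedge\,\cdot\,)=-L(\sigma_0)$. Let $\theta_1$ be the form which takes the coefficient of $w_0\wedge w_2\wedge w_{-2}$ with respect to the basis $w_l$. It satisfies $\theta_1(\sigma_0\wedge\,\cdot\,)=0$. So (ii) holds for $\theta=\theta_0+s\theta_1$ and every $s\in\CC$.

For (iii), we first note that $\sigma\mapsto\sigma p+D\sigma r$ is surjective. Indeed, a vector $u$ orthogonal to the image satisfies $u\wedge p+Du\wedge r=0$. Then both $u$ and $Du$ lie in $\langle w_1,w_{-1}\rangle$, so $u=0$.

Now let $R=\langle p,r\rangle^\perp=\langle w_0,w_2,w_{-2}\rangle$. On tangent vectors with $\sigma\in\wed^2R$ we have $\dot f=0$, and the term $M\dot t$ fills out $\langle p,r\rangle$. Modulo this plane, $\dot f'$ is a map $\wed^2R\to R^\vee$. It is the sum of a map independent of $s$ and of $s$ times the isomorphism defined by $\theta_1$. It is therefore invertible for general $s$, which proves (iii).
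\end{proof}

\begin{theorem}\label{thm:two}
The moduli space $\cF_{22,2}$ is rational.
\end{theorem}

\begin{proof}
Over the open subset of $Y\times Y$ where $V\to\cN_\Lambda\oplus\cN_{\Lambda'}$ is surjective, the variety $I\times_{\PP(V)}I$ is a $\PP^9$-bundle of dimension $33$. The variety $I^\circ\times_{B^\circ}I^\circ$ is irreducible of the same dimension, and it meets this bundle by Lemma~\ref{lem:two}. Hence the two are birational.

The stabilizer in $\SO(W)$ of a general point of $Y$ consists of sign changes of its orthonormal basis. So $\SO(W)$ acts generically freely on $Y\times Y$. By Corollary~\ref{cor:quotients} and the no-name lemma,
$$\cF_{22,2}\sim(Y\times Y)/\SO(W)\times\PP^9.$$
The stable locus of $\LG$ is an open subset of the $\PP^3$-bundle $\PP(E^\vee\otimes A)$ over $Y$, where $A$ is now a constant vector space. Moreover, $\LG$ is $\SO(W)$-birational to the space $\Sym^2W$ of self-adjoint operators. Therefore
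$$\cF_{22,2}\sim(\Sym^2W\oplus\Sym^2W)/\SO(W)\times\PP^3.$$

Diagonalizing the first operator reduces $\SO(W)$ to the group $N$ of signed permutation matrices of determinant $1$. This group acts faithfully on the space $\CC^{10}$ of off-diagonal entries of the second operator. So the last quotient is birational to $\CC^{10}/N\times\Aff^{10}$. The group $N$ is isomorphic to the Weyl group of type $D_5$, whose reflection representation $\CC^5$ has a rational quotient. The no-name lemma gives
$$\CC^{10}/N\times\Aff^5\sim(\CC^{10}\oplus\CC^5)/N\sim\Aff^{15},$$
and the theorem follows.
\end{proof}

\section{The moduli spaces in genus $22$: a summary}

Table~\ref{tab:summary} compares our results with the earlier ones known to us. The rationality of $\cF_{22}$ remains open. By Corollary~\ref{cor:quotients}, it is a question about the quotient of a double cover of $\PP^{29}$ by $\SO(W)$.

\begin{table}[h]
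\begin{tabular}{|c|l|l|}
\hline
space&earlier results&this paper\\\hline\hline
$\cC_{42}$&uniruled \cite{Lai17}, unirational \cite{FV21}&rational (Theorem~\ref{thm:C42})\\\hline
$\cF_{22}$&unirational \cite{FV21}&Mukai model (Theorem~\ref{thm:model})\\\hline
$\cF_{22,1}$&unirational \cite{FV21}&rational (Theorem~\ref{thm:one})\\\hline
$\cF_{22,2}$&&rational (Theorem~\ref{thm:two})\\\hline
\end{tabular}
\caption{\label{tab:summary}Birational geometry in genus $22$}
\end{table}

\begin{thebibliography}{BBB12}

\bibitem[AB84]{AB84} M.~F. Atiyah and R.~Bott, \emph{The moment map and equivariant cohomology}, Topology \textbf{23} (1984), 1--28.

\bibitem[BBB12]{BBB12} F.~Bogomolov, C.~B\"ohning and H.-C. Graf von Bothmer, \emph{Linear bounds for levels of stable rationality}, Cent. Eur. J. Math. \textbf{10} (2012), 466--520.

\bibitem[BK85]{BK85} F.~A. Bogomolov and P.~I. Katsylo, \emph{Rationality of some quotient varieties}, Mat. Sb. \textbf{126} (1985), 584--589.

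\bibitem[Bra21]{Bra21} E.~Brakkee, \emph{Two polarised K3 surfaces associated to the same cubic fourfold}, Math. Proc. Cambridge Philos. Soc. \textbf{171} (2021), 51--64.

\bibitem[Dol12]{Dol12} I.~V. Dolgachev, \emph{Classical algebraic geometry: a modern view}, Cambridge University Press, 2012.

\bibitem[FV21]{FV21} G.~Farkas and A.~Verra, \emph{The unirationality of the moduli space of K3 surfaces of genus 22}, Math. Ann. \textbf{380} (2021), 953--973.

\bibitem[GHS07]{GHS07} V.~Gritsenko, K.~Hulek and G.~K. Sankaran, \emph{The Kodaira dimension of the moduli of K3 surfaces}, Invent. Math. \textbf{169} (2007), 519--567.

\bibitem[Has00]{Has00} B.~Hassett, \emph{Special cubic fourfolds}, Compositio Math. \textbf{120} (2000), 1--23.

\bibitem[HL10]{HL10} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[Huy06]{Huy06} D.~Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

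\bibitem[Lai17]{Lai17} K.-W. Lai, \emph{New cubic fourfolds with odd-degree unirational parametrizations}, Algebra Number Theory \textbf{11} (2017), 1597--1626.

\bibitem[Men26]{Men26} J.~Meng, \emph{Projective models of genus 21 K3 surfaces}, arXiv:2611.20018.

\bibitem[Muk87]{Muk87} S.~Mukai, \emph{On the moduli space of bundles on K3 surfaces, I}, in: Vector bundles on algebraic varieties (Bombay, 1984), Tata Institute of Fundamental Research, 1987, 341--413.

\bibitem[Muk88]{Muk88} S.~Mukai, \emph{Curves, K3 surfaces and Fano 3-folds of genus $\le10$}, in: Algebraic geometry and commutative algebra, Vol.~I, Kinokuniya, 1988, 357--377.

\bibitem[Muk92]{Muk92} S.~Mukai, \emph{Polarized K3 surfaces of genus 18 and 20}, in: Complex projective geometry, London Math. Soc. Lecture Note Ser. \textbf{179}, 1992, 264--276.

\bibitem[Muk06]{Muk06} S.~Mukai, \emph{Polarized K3 surfaces of genus thirteen}, Adv. Stud. Pure Math. \textbf{45} (2006), 315--326.

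\bibitem[Muk16]{Muk16} S.~Mukai, \emph{K3 surfaces of genus sixteen}, Adv. Stud. Pure Math. \textbf{70} (2016), 379--396.

\bibitem[Mum68]{Mum68} D.~Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. \textbf{9} (1968), 195--204.

\bibitem[Qui26]{Qui26} \emph{Quiver representations on K3 surfaces}, preprint, arXiv:2612.20680.

\bibitem[RS23]{RS23} F.~Russo and G.~Staglian\`o, \emph{Trisecant flops, their associated K3 surfaces and the rationality of some cubic fourfolds}, J. Eur. Math. Soc. \textbf{25} (2023), 2435--2482.

\bibitem[Voi03]{Voi03} C.~Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem[Yos99]{Yos99} K.~Yoshioka, \emph{Some examples of Mukai's reflections on K3 surfaces}, J. Reine Angew. Math. \textbf{515} (1999), 97--123.

\end{thebibliography}

\end{document}
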